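\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\dom}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\rad}[1]{\|#1\|_{\mathrm{rad}}}

\begin{document}

\title[$H_\infty$-calculus for noncommutative diffusion semigroups]
{Bounded $H_\infty$-calculus for noncommutative diffusion semigroups without positivity or complete contractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study contraction semigroups on the $L_p$-spaces of a semifinite von Neumann algebra, assuming neither positivity nor complete boundedness. Their negative generators are shown to be $R$-sectorial for every $1<p<\infty$, and to have a bounded $H_\infty$-calculus if $p$ or its conjugate is an even integer. It follows that every noncommutative diffusion semigroup has a bounded $H_\infty$-calculus on $L_p$ for all $1<p<\infty$, with the optimal angle $\arcsin|1-2/p|$. This answers a question of Junge, Le Merdy and Xu. Applications concern square functions and maximal regularity.
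\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

A bounded $H_\infty$-calculus for the generator of a semigroup gives access to spectral multipliers, Littlewood--Paley inequalities and maximal regularity. On a measure space, such a calculus exists on $L_p$, $1<p<\infty$, for every self-adjoint semigroup that is contractive on $L_1$ and $L_\infty$. This goes back to Stein \cite{Ste} and Cowling \cite{Cow}. The optimal angle $\arcsin|1-2/p|$ was obtained by Carbonaro and Dragi\v cevi\'c \cite{CD}.

Junge, Le Merdy and Xu \cite[Chapter 5]{JLX} introduced the corresponding class of \emph{noncommutative diffusion semigroups} on a semifinite von Neumann algebra and left open whether Cowling's theorem extends to it. They proved $R$-sectoriality for $2$-positive diffusion semigroups, using the maximal ergodic theorem of Junge and Xu \cite{JX}, and they established the calculus for several families of examples. Further positive answers come from dilations; see, for instance, Arhancet \cite{Arh}. However, even completely positive contractions on a noncommutative $L_p$-space need not have a dilation \cite{JL}. The maximal ergodic theorem has recently been extended to contractions on a single noncommutative $L_p$-space \cite{Akc}, again under the assumption of positivity. On a measure space, a contraction of $L_1$ and $L_\infty$ is dominated by a positive one and extends to vector-valued functions. In the noncommutative setting it need not even be completely bounded, as the transposition of infinite matrices shows.

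In this paper we answer the question in the generality in which it was posed. Every noncommutative diffusion semigroup has a bounded $H_\infty$-calculus on $L_p$, $1<p<\infty$, on each sector of half-angle greater than $\arcsin|1-2/p|$ (Theorem \ref{thm:main}). The proof rests on two results about a semigroup that is only assumed to be contractive on one space $L_p$. Its negative generator is always $R$-sectorial of angle at most $\pi/2$ (Theorem \ref{thm:R}), and it has a bounded $H_\infty$-calculus if $p$ or $p'$ is an even integer (Theorem \ref{thm:even}). The second result yields the existence of the calculus by interpolation, and the first determines its angle. Both are derived in Section \ref{sec:4} from a weighted resolvent estimate, which is proved in Section \ref{sec:3} by expanding $\|x\|_p^p$ around an almost invariant element. The semigroup is never applied to matrices over $L_p$. Diffusion semigroups and applications are treated in Section \ref{sec:5}.

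Several ingredients have a history. That contractivity alone can force unconditionality in $L_p$ is the content of the theorem of Dor and Odell \cite{DO} on monotone bases. Following a homogeneous functional along a martingale or a semigroup is the method of \cite{Bur} and \cite{CD}, and second order expansions of noncommutative $L_p$-norms were used by Ricard and Xu \cite{RX}. Our functionals $N_x$ are noncommutative versions of the shifted $N$-functions from the theory of the $p$-Laplacian \cite{DE}. The angle of analyticity for certain classes of noncommutative diffusion semigroups was found by Kriegler \cite{Kri}.

\section{Noncommutative $L_p$-spaces: Notation and known facts}\label{sec:2}

Throughout, $\M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$, and $L_p=L_p(\M)$ carries the norm $\|x\|_p=\tau(|x|^p)^{1/p}$. We refer to \cite{PX2} for H\"older's and Clarkson's inequalities, duality and complex interpolation. For $1<p<\infty$ the space $L_p$ is uniformly convex, uniformly smooth and UMD.

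\begin{definition}\label{def:diff}
A \emph{diffusion semigroup} on $\M$ is a point-weak$^*$ continuous semigroup $(T_t)_{t\ge0}$ of normal linear contractions of $\M$ such that
$$\tau\big(T_t(x)y^*\big)=\tau\big(xT_t(y)^*\big)\qquad\forall\;x,y\in\M\cap L_1\quad\forall\;t\ge0.$$
\end{definition}

Such a semigroup induces consistent strongly continuous contraction semigroups on $L_p$, $1\le p<\infty$, which are self-adjoint for $p=2$; see \cite[Chapter 5]{JLX}. The generator on $L_p$ is denoted by $-A_p$. For example, on $\M=B(\ell_2)$ the maps $x\mapsto e^{-t}(x\cosh t-x^{\top}\sinh t)$ form a diffusion semigroup, and for $t>0$ they are neither positive nor completely bounded.

We shall use that $a\mapsto a^\theta$ is operator monotone for $0<\theta\le1$, and that
\begin{equation}\label{eq:ando}
 \|a^\theta-b^\theta\|_{q/\theta}\le\|a-b\|_q^\theta\qquad\forall\;0\le a,b\in L_q,\quad q\ge1.
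\end{equation}
Moreover, for $0<\gamma\le p$ the maps $a\mapsto|a|^\gamma$ and $a\mapsto\mathrm{sgn}(a)|a|^\gamma$ are continuous from the self-adjoint part of $L_p$ to $L_{p/\gamma}$. For these facts see \cite{Ric}.

Next we recall the noncommutative inequalities of Stein and Doob, due to Pisier and Xu \cite{PX1} and to Junge \cite{Jun}.

\begin{theorem}\label{thm:mart}
Let $1<q<\infty$, and let $E_1,\ldots,E_n$ be the trace preserving conditional expectations onto an increasing sequence of von Neumann subalgebras on which the trace is semifinite.
\begin{itemize}
\item[i$)$] For all $b_1,\ldots,b_n\in L_q$,
$$\Big\|\Big(\sum_kE_k(b_k)E_k(b_k)^*\Big)^{1/2}\Big\|_q\le C_q\Big\|\Big(\sum_kb_kb_k^*\Big)^{1/2}\Big\|_q.$$
\item[ii$)$] For each $0\le a\in L_q$ there is a $G\in L_q$ with $E_ka\le G$ for all $k$ and $\|G\|_q\le C_q\|a\|_q$.
\end{itemize}
\end{theorem}

We write $a\lesssim b$ if $a\le Cb$ with a constant that depends only on $p$ and on the angles under consideration, and $a\approx b$ if $a\lesssim b\lesssim a$. All semigroups on $L_p$ are strongly continuous.

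\section{A weighted resolvent estimate}\label{sec:3}

In this section we fix $2<p<\infty$ and write
\begin{equation}\label{eq:alpha}
 \alpha=\frac p2-1=m+\theta,\qquad m\in\{0,1,2,\ldots\},\quad 0\le\theta<1.
\end{equation}

\subsection{Expansion of the norm}\label{sec:3.1}

Let $\Phi(x)=\|x\|_p^p$. This is a convex differentiable function on $L_p$, and its derivative $\Phi'(x)$ is a real-linear functional. We consider the remainder
$$B(x,h)=\Phi(x+h)-\Phi(x)-\Phi'(x)h\ge0.$$
To describe it, we equip $M_2(\M)$ with the trace $\frac12\mathrm{tr}\otimes\tau$, again denoted by $\tau$, and set
$$\wh x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}.$$
The map $x\mapsto\wh x$ is a real-linear isometry with self-adjoint values, and $\Phi'(x)h=p\,\tau(\wh x|\wh x|^{p-2}\wh h)$. Define
\begin{align*}
 N_x(h)&=\big\||\wh x|^\alpha\wh h\big\|_2^2+\|h\|_p^p
 =\tfrac12\big\||x^*|^\alpha h\big\|_2^2+\tfrac12\big\||x|^\alpha h^*\big\|_2^2+\|h\|_p^p,\\
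 \rho(x,y)&=\big\|\wh x|\wh x|^\alpha-\wh y|\wh y|^\alpha\big\|_2 .
\end{align*}
Then $\rho$ satisfies the triangle inequality. The function $N_x$ is continuous and convex, and for $|c|=1$ and $s\ge1$ we have
\begin{equation}\label{eq:N}
\begin{gathered}
 N_x(ch)=N_x(h),\qquad s^2N_x(h)\le N_x(sh)\le s^pN_x(h),\\
 N_x(h+k)\lesssim N_x(h)+N_x(k).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:breg}
For all $x,h\in L_p$,
$$B(x,h)\approx\rho(x,x+h)^2\approx N_x(h).$$
\end{lemma}
\begin{proof}
All three quantities are expressed by the self-adjoint elements $a=\wh x$ and $b=\wh x+\wh h$. We prove the estimates for arbitrary self-adjoint $a,b\in L_p(M_2(\M))$ and write $k=b-a$. By continuity we may assume that $a=\sum_is_ie_i$ and $b=\sum_jt_jf_j$, where $(e_i)$ and $(f_j)$ are two finite partitions of the same projection of finite trace.

{\bf Step 1:} By Taylor's formula, for real $s$ and $t$,
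$$|t|^p-|s|^p-ps|s|^{p-2}(t-s)\approx\big(t|t|^\alpha-s|s|^\alpha\big)^2\approx\big(|s|^{2\alpha}+|t|^{2\alpha}\big)(t-s)^2.$$
As in Connes' joint distribution argument \cite{Con}, we insert $(s_i,t_j)$, multiply by $\tau(e_if_j)\ge0$ and sum. Since $\sum_{i,j}u(s_i)v(t_j)\tau(e_if_j)=\tau(u(a)v(b))$, this gives
\begin{equation}\label{eq:breg1}
 B\approx\rho^2\approx\big\||a|^\alpha k\big\|_2^2+\big\||b|^\alpha k\big\|_2^2 .
\end{equation}
Clarkson's inequality and convexity yield
$$\tfrac12\Phi(a)+\tfrac12\Phi(b)\ge\Phi(a+k/2)+\Phi(k/2)\ge\Phi(a)+\tfrac12\Phi'(a)k+2^{-p}\|k\|_p^p,$$
so that $B\ge2^{1-p}\|k\|_p^p$. Hence $N\lesssim B$.

{\bf Step 2:} For the converse we may assume, by homogeneity, that $\||a|^\alpha k\|_2\le1$ and $\|k\|_p\le1$. We have to show that $\||b|^\alpha k\|_2\lesssim1$. The three lines theorem, applied to $z\mapsto|a|^{\alpha z}k$, gives
\begin{equation}\label{eq:three}
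 \big\||a|^\beta k\big\|_{p/(\beta+1)}\le1\qquad\forall\;0\le\beta\le\alpha.
\end{equation}
Now $b^mk=(a+k)^mk$ is a sum of $2^m$ products
$$w=(a^{j_1}k)\cdots(a^{j_l}k),\qquad (j_1+1)+\ldots+(j_l+1)=m+1.$$
By \eqref{eq:three} and H\"older's inequality, $\|w\|_{p/(m+1)}\le1$ and $\||a|^\theta w\|_2\le1$. If $\theta=0$, we are done. Otherwise we use $b^2\le2(a^2+k^2)$, operator monotonicity and \eqref{eq:ando} to obtain
\begin{align*}
 2^{-\theta}\big\||b|^\theta w\big\|_2^2&\le\tau\big(w^*(a^2+k^2)^\theta w\big)\\
 &\le\big\||a|^\theta w\big\|_2^2+\big\|(a^2+k^2)^\theta-(a^2)^\theta\big\|_{p/(2\theta)}\|w\|_{p/(m+1)}^2\le2.
\end{align*}
Since $\||b|^\alpha k\|_2=\||b|^\theta b^mk\|_2$, the claim follows.
\end{proof}

\begin{corollary}\label{cor:N}
For all $x,y,h\in L_p$ and $\delta>0$,
\begin{align}
 N_y(h)&\lesssim N_x(h)+\rho(x,y)^2,\label{eq:base}\\
 \big|\big(\Phi'(x+y)-\Phi'(x)\big)h\big|&\le\delta N_x(y)+C_\delta N_x(h),\label{eq:young}\\
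 N_x(y)&\lesssim\big(\Phi'(x+y)-\Phi'(x)\big)y.\label{eq:mono}
\end{align}
\end{corollary}
\begin{proof}
By Lemma \ref{lem:breg} and \eqref{eq:N},
$$N_y(h)\lesssim\rho(y,x)^2+\rho(x,y+h)^2\lesssim\rho(x,y)^2+N_x(y-x)+N_x(h),$$
which proves \eqref{eq:base}. Next,
$$\big(\Phi'(x+y)-\Phi'(x)\big)h=B(x,y+h)-B(x,y)-B(x+y,h)\lesssim N_x(y)+N_x(h).$$
Replacing $h$ by $\pm sh$ with large $s$ and dividing by $s$ gives \eqref{eq:young}. The right-hand side of \eqref{eq:mono} equals $B(x,y)+B(x+y,-y)$.
\end{proof}

\subsection{The resolvent near an almost invariant element}\label{sec:3.2}

Let $-A$ generate a contraction semigroup on $L_p$. Differentiating $\Phi(e^{-tA}x)$ at $t=0$ shows that
\begin{equation}\label{eq:accr}
 \Phi'(x)Ax\ge0\qquad\forall\;x\in\dom(A).
\end{equation}
We measure how far $x\in\dom(A)$ is from being invariant at the time scale $t\ge0$ by
\begin{equation}\label{eq:kappa}
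 \kappa_t(x)=\Phi(x+tAx)-\Phi(x)=t\,\Phi'(x)Ax+B(x,tAx).
\end{equation}
Both summands on the right are nonnegative. As a function of $t$, the quantity $\kappa_t(x)$ is convex and vanishes at $0$, hence is nondecreasing.

\begin{proposition}\label{prop:res}
Let $0<\vartheta_0<\pi/2$ and $\delta>0$. For all $\lambda\ne0$ with $|\arg\lambda|\le\vartheta_0$,
$$N_x\big(\lambda(\lambda+A)^{-1}h\big)\le C_\delta N_x(h)+\delta\,\kappa_{1/|\lambda|}(x)\qquad\forall\;x\in\dom(A)\quad\forall\;h\in L_p,$$
where $C_\delta$ depends only on $p$, $\vartheta_0$ and $\delta$.
\end{proposition}
\begin{proof}
Write $\lambda=e^{i\vartheta}/t$ and $y=\lambda(\lambda+A)^{-1}h$, so that $tAy=e^{i\vartheta}(h-y)$. For $c=e^{i\gamma}$ let $\Delta_c=\Phi'(x+cy)-\Phi'(x)$. Applying \eqref{eq:accr} to $x+cy$, we find
\begin{align*}
 \cos\vartheta\;\Delta_c(cy)\le{}&t\,\Phi'(x)Ax+\Delta_c\big(tAx+ce^{i\vartheta}h\big)\\
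 &+\Phi'(x)\big(ce^{i\vartheta}(h-y)\big)-\sin\vartheta\;\Delta_c(icy).
\end{align*}
We average over $0\le\gamma\le2\pi$. Both terms in the second line have mean zero, because $\Phi'(x)$ is real-linear and $\Phi'(x+cy)(icy)=\partial_\gamma\Phi(x+e^{i\gamma}y)$. By \eqref{eq:mono}, and by \eqref{eq:young} with a sufficiently small parameter, it follows that
$$N_x(y)\lesssim t\,\Phi'(x)Ax+N_x(tAx)+N_x(h)\lesssim\kappa_t(x)+N_x(h).$$
Now replace $h$ by $sh$ with large $s$, divide by $s^2$ and use \eqref{eq:N}.
\end{proof}

\section{Bounded $H_\infty$-calculus for contraction semigroups}\label{sec:4}

\subsection{Short review of $R$-sectoriality and the $H_\infty$-calculus}\label{sec:4.1}

Our reference for this subsection is \cite{KuWe}. Let $1<p<\infty$, and let $\eps_1,\eps_2,\ldots$ be independent random signs. For a finite sequence $h=(h_k)$ in $L_p$ put
$$\rad h=\Big(\E\Big\|\sum_k\eps_kh_k\Big\|_p^p\Big)^{1/p}.$$
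A set of operators on $L_p$ is \emph{$R$-bounded} if $\rad{(S_kh_k)}\le C\rad h$ for all finite sequences $(S_k)$ in the set and all $h$. We need three standard properties.
\begin{itemize}
\item[(R1)] It suffices to test the inequality on pairwise different operators $S_k$; see \cite{CPSW}.
\item[(R2)] Let $F$ be a bounded holomorphic operator-valued function on the sector $\Sigma_\nu=\{z\ne0:|\arg z|<\nu\}$, and let $0<\vartheta<\nu$. If the sets $\{F(2^k\lambda):k\in\Z\}$ with $\arg\lambda=\pm\vartheta$ are $R$-bounded with a common constant, then $F(\Sigma_\vartheta)$ is $R$-bounded.
\item[(R3)] The adjoints of an $R$-bounded set on $L_p$ form an $R$-bounded set on $L_{p'}$.
\end{itemize}

A closed densely defined operator $A$ is \emph{sectorial} of angle at most $\omega<\pi$ if, for each $\omega<\nu<\pi$, the operators $z(z-A)^{-1}$ with $z\neq0$ and $|\arg z|\ge\nu$ exist and form a bounded set. If these sets are $R$-bounded, $A$ is \emph{$R$-sectorial} of angle at most $\omega$. We do not require $A$ to be injective.

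Let $H_0(\Sigma_\sigma)$ consist of the holomorphic functions $\varphi$ on $\Sigma_\sigma$ that satisfy $|\varphi(z)|\le C\min(|z|^s,|z|^{-s})$ for some $s>0$. For $\omega<\nu<\sigma$ one sets
\begin{equation}\label{eq:dunford}
 \varphi(A)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\varphi(z)(z-A)^{-1}\,dz.
\end{equation}

\begin{definition}
The operator $A$ has a \emph{bounded $H_\infty$-calculus} on $\Sigma_\sigma$ if
$$\|\varphi(A)\|\le C\|\varphi\|_\infty\qquad\forall\;\varphi\in H_0(\Sigma_\sigma).$$
\end{definition}

This property passes to the adjoint. Since $L_p$ is reflexive, it is the direct sum of the kernel of $A$ and the closure of its range. On the second summand the calculus extends to all bounded holomorphic functions. Applied on that summand, a result of Kalton and Weis \cite[Section 5]{KaWe} reads as follows.

\begin{theorem}\label{thm:KW}
If $A$ has a bounded $H_\infty$-calculus on some sector and is $R$-sectorial of angle at most $\omega$, then it has a bounded $H_\infty$-calculus on $\Sigma_\sigma$ for every $\omega<\sigma<\pi$.
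\end{theorem}

\subsection{$R$-sectoriality}\label{sec:4.2}

\begin{theorem}\label{thm:R}
Let $1<p<\infty$, and let $-A$ generate a contraction semigroup on $L_p(\M)$. Then $A$ is $R$-sectorial of angle at most $\pi/2$.
\end{theorem}

We shall build up a random sum scale by scale, starting with the lowest frequency. Each partial sum is almost invariant at the next scale and can therefore serve as the element $x$ in Proposition \ref{prop:res}. The resulting weights are controlled by the following lemma, in which $A$ does not appear.

\begin{lemma}\label{lem:para}
Let $2<p<\infty$, let $y=(y_k)$ and $h=(h_k)$, $1\le k\le n$, be sequences in $L_p$, and put $r_k=\sum_{j\le k}\eps_jy_j$, $r_0=0$. Then
$$\sum_k\E N_{r_{k-1}}(h_k)\lesssim\rad y^{p-2}\rad h^2+\rad h^p.$$
\end{lemma}
\begin{proof}
Clarkson's inequality gives $\sum_k\|h_k\|_p^p\le\rad h^p$. To estimate the other part of $N$, we work in the algebra of bounded $M_2(\M)$-valued functions of $\eps_1,\ldots,\eps_n$, with the trace $\E\otimes\tau$. Let $E_k$ be the conditional expectation given $\eps_1,\ldots,\eps_{k-1}$, and let $g=\wh r_n$ and $g_k=E_kg=\wh r_{k-1}$. With $m$ and $\theta$ from \eqref{eq:alpha}, define
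$$b_{k,j}=g_k^j\wh h_k,\qquad \beta_j=\Big\|\Big(\sum_kb_{k,j}b_{k,j}^*\Big)^{1/2}\Big\|_{p/(j+1)},\qquad0\le j\le m.$$
All these exponents are at least $2$. From $\sum_k\wh h_k^2=\E(\sum_k\eps_k\wh h_k)^2$ and Jensen's inequality in $L_{p/2}$ we get $\beta_0\le\rad h$. Since $b_{k,j}$ lies in the range of $E_k$, we have $b_{k,j+1}=E_k(g\,b_{k,j})$. Theorem \ref{thm:mart} i) and H\"older's inequality thus yield $\beta_{j+1}\lesssim\|g\|_p\beta_j$, and so
$$\beta_m\lesssim\|g\|_p^m\rad h.$$
As $\|g\|_p=\rad y$, this proves the lemma if $\theta=0$. If $\theta>0$, Theorem \ref{thm:mart} ii) provides a $G$ with $g_k^2\le E_k(g^2)\le G$ and $\|G\|_{p/2}\lesssim\|g\|_p^2$. By operator monotonicity,
$$\sum_k\big\||g_k|^\alpha\wh h_k\big\|_2^2=\sum_k\big\||g_k|^\theta b_{k,m}\big\|_2^2\le\E\,\tau\Big(G^\theta\sum_kb_{k,m}b_{k,m}^*\Big)\le\|G\|_{p/2}^\theta\,\beta_m^2.$$
The last expression is $\lesssim\|g\|_p^{p-2}\rad h^2$.
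\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R}]
For $p=2$ every bounded set is $R$-bounded. By (R3) we may therefore assume that $p>2$. Fix $\lambda\ne0$ with $\arg\lambda=\vartheta\in(-\pi/2,\pi/2)$, and let $\lambda_k=2^k\lambda$ and $t_k=1/|\lambda_k|$. Given $h_1,\ldots,h_n\in L_p$, put
$$y_k=\lambda_k(\lambda_k+A)^{-1}h_k,\qquad r_k=\sum_{j\le k}\eps_jy_j.$$
In view of (R1) and (R2), it is enough to show that $\rad y\lesssim\rad h$, with a constant independent of $|\lambda|$ and $n$.

{\bf Step 1:} Define
$$a_k=\E\Phi(r_k)-\E\Phi(r_{k-1}),\qquad b_k=\E N_{r_{k-1}}(h_k).$$
Then $\sum_ka_k=\rad y^p$. The term $\Phi'(r_{k-1})(\eps_ky_k)$ has mean zero, so
$$a_k=\E B(r_{k-1},\eps_ky_k)\approx\E N_{r_{k-1}}(y_k).$$
Since $r_{k-1}\in\dom(A)$, Proposition \ref{prop:res} shows that, for every $\delta>0$,
\begin{equation}\label{eq:ak}
 a_k\le C_\delta b_k+\delta\,\E\kappa_{t_k}(r_{k-1}).
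\end{equation}

{\bf Step 2:} We claim that
\begin{equation}\label{eq:defect}
 \sum_k\E\kappa_{t_k}(r_{k-1})\lesssim\sum_k(a_k+b_k).
\end{equation}
With $u_j=t_jAy_j=e^{i\vartheta}(h_j-y_j)$ we have $t_kAr_{k-1}=\sum_{j<k}2^{j-k}\eps_ju_j$. The weights $2^{j-k}$ have sum at most $1$. Convexity of $\Phi$ therefore implies
$$\kappa_{t_k}(r_{k-1})\le\sum_{j<k}2^{j-k}\big(\Phi(r_{k-1}+\eps_ju_j)-\Phi(r_{k-1})\big).$$
Fix $j<k$ and let $r'=r_{k-1}-\eps_jy_j$. This random element is independent of $\eps_j$, and $\E\Phi(r')\le\E\Phi(r_{k-1})$. Using \eqref{eq:base}, we obtain
\begin{align*}
 \E\Phi(r_{k-1}+\eps_ju_j)-\E\Phi(r_{k-1})&\le\E B\big(r',\eps_j(y_j+u_j)\big)\\
 &\lesssim a_j+b_j+\E\rho(r_{j-1},r')^2.
\end{align*}
Furthermore, $r'-r_{j-1}$ has mean zero and is independent of $r_{j-1}$. Hence
$$\E\rho(r_{j-1},r')^2\approx\E B(r_{j-1},r'-r_{j-1})=\E\Phi(r')-\E\Phi(r_{j-1})\le a_j+\ldots+a_{k-1}.$$
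For each $l$, the sum of $2^{j-k}$ over all pairs with $j\le l<k$ is at most $2$. This proves \eqref{eq:defect}.

{\bf Step 3:} We sum \eqref{eq:ak} over $k$, insert \eqref{eq:defect} and choose $\delta$ small. Together with Lemma \ref{lem:para} this gives
$$\rad y^p=\sum_ka_k\lesssim\sum_kb_k\lesssim\rad y^{p-2}\rad h^2+\rad h^p,$$
and $\rad y\lesssim\rad h$ follows.
\end{proof}

\subsection{Even exponents}\label{sec:4.3}

\begin{theorem}\label{thm:even}
Let $p$ or $p'$ be an even integer, and let $-A$ generate a contraction semigroup on $L_p(\M)$. Then $A$ has a bounded $H_\infty$-calculus on $\Sigma_\sigma$ for every $\pi/2<\sigma<\pi$, with a constant depending only on $p$ and $\sigma$.
\end{theorem}

For $p=2$ this is a classical fact about Hilbert spaces. By duality it remains to consider $p>2$. We may also assume that
\begin{equation}\label{eq:bounded}
 A\text{ is bounded and }\|e^{-tA}\|\le e^{-\delta t}\text{ for some }\delta>0.
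\end{equation}
Indeed, the operators $A_\delta=\delta+A(1+\delta A)^{-1}$ satisfy \eqref{eq:bounded}. As $\delta\to0$, their resolvents converge strongly to that of $A$ in the open left half-plane. Hence $\varphi(A_\delta)\to\varphi(A)$ strongly for $\varphi\in H_0(\Sigma_\sigma)$, by dominated convergence in \eqref{eq:dunford}.

Assume \eqref{eq:bounded}. For $x\in L_p$ and $k\in\Z$ we set
$$\chi(z)=\prod_{j=0}^\infty(1+2^{-j}z)^{-1},\qquad x_k=\chi(2^{-k}A)x,\qquad d_kx=x_{k+1}-x_k=2^{-k}Ax_k.$$
The operators $\chi(2^{-k}A)$ are contractions. They converge in norm, at a geometric rate, to $1$ as $k\to\infty$ and to $0$ as $k\to-\infty$. In particular,
$$[x,f]=\sum_{k\in\Z}N_{x_k}(d_kf)$$
is finite for all $x,f\in L_p$, and as a function of $f$ it has the properties \eqref{eq:N}. For a given $x$, the numbers $q_k=\kappa_{2^{-k}}(x_k)=\Phi(x_{k+1})-\Phi(x_k)$ satisfy
\begin{equation}\label{eq:qk}
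 \sum_kq_k=\Phi(x),\qquad\rho(x_k,x_{k+1})^2\approx N_{x_k}(d_kx)\lesssim q_k.
\end{equation}
The next two lemmas hold for all $2<p<\infty$.

\begin{lemma}\label{lem:energy}
We have $[x,x]\approx\Phi(x)$ for all $x\in L_p$.
\end{lemma}
\begin{proof}
The upper estimate for $[x,x]$ is contained in \eqref{eq:qk}. For the lower one, abbreviate $d_k=d_kx$, $n_k=N_{x_k}(d_k)$ and $e_k=\Phi'(x_k)d_k$. By \eqref{eq:kappa},
$$0\le e_k\le q_k\le e_k+Cn_k.$$
It thus suffices to show that $\sum e_k\lesssim\sum n_k$. From $d_{k+1}=2^{-k-1}A(x_k+d_k)$ we get
$$2^{-k}A(x_k-2d_k)=3d_k-4d_{k+1},$$
so that \eqref{eq:accr} yields
$$0\le3\,\Phi'(x_k-2d_k)d_k-4\,\Phi'(x_k-2d_k)d_{k+1}.$$
We replace $\Phi'(x_k-2d_k)$ by $\Phi'(x_k)$ in the first term and by $\Phi'(x_{k+1})$ in the second. By \eqref{eq:young} and \eqref{eq:base} the errors are $\lesssim n_k+n_{k+1}$. Therefore
$$4e_{k+1}\le3e_k+C(n_k+n_{k+1}).$$
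Since $\sum e_k<\infty$, summation over $k$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\pi/2<\sigma<\pi$ and $\varphi\in H_0(\Sigma_\sigma)$ with $\|\varphi\|_\infty\le1$. Then
$$[x,\varphi(A)f]\lesssim[x,f]+\Phi(x)\qquad\forall\;x,f\in L_p.$$
\end{lemma}
\begin{proof}
With $u=\chi(z)$ and $v=\chi(z/2)$, define
$$\psi(z)=v-u=z\chi(z),\qquad\eta(z)=3(u+v)-2(u^2+uv+v^2).$$
On $\Sigma_\sigma$ we have $|\chi(z)|\lesssim(1+|z|)^{-2}$ and $|\chi(z)-1|\lesssim|z|$. Consequently,
\begin{equation}\label{eq:decay}
 |\psi(z)|+|\eta(z)|\lesssim\min(|z|,|z|^{-1}).
\end{equation}
Note that $d_k=\psi(2^{-k}A)$ and $\eta\psi=(3v^2-2v^3)-(3u^2-2u^3)$. The series $\sum_j\eta(2^{-j}A)d_jf$ thus telescopes, and its sum is $f$. Fixing $\pi/2<\nu<\sigma$, we obtain
$$d_k\varphi(A)f=\sum_j\frac1{2\pi i}\int_{\partial\Sigma_\nu}\varphi(z)\psi(2^{-k}z)\eta(2^{-j}z)\;z(z-A)^{-1}d_jf\;\frac{dz}z.$$
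Let $\Gamma_l$ be the part of the contour on which $2^l\le|z|<2^{l+1}$. By \eqref{eq:decay}, the scalar measure in the $j$-th integral has total variation $\lesssim2^{-|k-l|-|l-j|}$ on $\Gamma_l$. The sum of these numbers over $j$ and $l$ is bounded. Jensen's inequality and \eqref{eq:N} therefore give
\begin{equation}\label{eq:jensen}
 N_{x_k}\big(d_k\varphi(A)f\big)\lesssim\sum_{j,l}2^{-|k-l|-|l-j|}\sup_{z\in\Gamma_l}N_{x_k}\big(z(z-A)^{-1}d_jf\big).
\end{equation}
Using \eqref{eq:base}, we pass from $N_{x_k}$ to $N_{x_l}$. We then apply Proposition \ref{prop:res} with $\lambda=-z$, noting that $\kappa_{1/|z|}(x_l)\le q_l$, and finally pass to $N_{x_j}$. This bounds the supremum in \eqref{eq:jensen} by a constant times
$$N_{x_j}(d_jf)+q_l+\rho(x_k,x_l)^2+\rho(x_l,x_j)^2.$$
By the triangle inequality for $\rho$ and \eqref{eq:qk}, we have $\sum_l\rho(x_l,x_{l+s})^2\lesssim s^2\Phi(x)$ for every $s\in\Z$. The assertion now follows by summing \eqref{eq:jensen} over $k$.
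\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Let $p=2m+2$ with $m\ge1$, assume \eqref{eq:bounded}, and let $\varphi$ be as in Lemma \ref{lem:local}. For $f\in L_p$ and $g=\varphi(A)f$ we have to show that $\Phi(g)\lesssim\Phi(f)$.

{\bf Step 1:} For $s\ge1$, the two preceding lemmas yield
$$s^2\Phi(g)\lesssim[g,\varphi(A)(sf)]\lesssim s^p[g,f]+\Phi(g).$$
Choosing $s$ large enough, we conclude that
\begin{equation}\label{eq:step1}
 \Phi(g)\lesssim[g,f].
\end{equation}

{\bf Step 2:} Let $s\ge1$ and $x=g+sf$. Since $sf=x-g$, the same lemmas give
$$s^2[x,f]\le[x,sf]\lesssim[x,x]+[x,g]\lesssim\Phi(x)+[x,f].$$
Hence there is an $s_0$, depending only on $p$ and $\sigma$, such that
\begin{equation}\label{eq:step2}
 [g+sf,f]\lesssim s^{-2}\Phi(g)+s^{p-2}\Phi(f)\qquad\forall\;s\ge s_0.
\end{equation}

{\bf Step 3:} Because $\alpha=m$ is an integer, $N_u(h)=\|\wh u^m\wh h\|_2^2+\|h\|_p^p$. For $u,v,h\in L_p$, the function $s\mapsto(\wh u+s\wh v)^m\wh h$ is a polynomial of degree at most $m$ with values in $L_2$. Its differences of order $m+1$ vanish, that is,
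$$\wh u^m\wh h=\sum_{l=1}^{m+1}(-1)^{l-1}\binom{m+1}l(\wh u+ls\wh v)^m\wh h.$$
Thus, uniformly in $s>0$,
\begin{equation}\label{eq:pencil}
 N_u(h)\lesssim\sum_{l=1}^{m+1}N_{u+lsv}(h).
\end{equation}
We apply this with $u=g_k$, $v=f_k$ and $h=d_kf$, and sum over $k$. In combination with \eqref{eq:step1} and \eqref{eq:step2} we arrive at
$$\Phi(g)\lesssim\sum_{l=1}^{m+1}[g+lsf,f]\lesssim s^{-2}\Phi(g)+s^{p-2}\Phi(f)\qquad\forall\;s\ge s_0.$$
For sufficiently large $s$ the first term on the right can be absorbed.
\end{proof}

The following consequence does not require self-adjointness.

\begin{corollary}\label{cor:all}
Let $-A_p$, $1<p<\infty$, be the generators of consistent contraction semigroups on the spaces $L_p(\M)$. Then each $A_p$ has a bounded $H_\infty$-calculus on $\Sigma_\sigma$ for every $\pi/2<\sigma<\pi$.
\end{corollary}
\begin{proof}
Choose an even integer $q$ with $q'<p<q$. The resolvents are Laplace transforms of the semigroups, so the operators $\varphi(A_{q'})$, $\varphi(A_p)$ and $\varphi(A_q)$ are consistent. Theorem \ref{thm:even} and complex interpolation give the result.
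\end{proof}

\section{Noncommutative diffusion semigroups}\label{sec:5}

For $1<p<\infty$ we write $\omega_p=\arcsin|1-2/p|$.

\begin{theorem}\label{thm:main}
Let $(T_t)$ be a diffusion semigroup on $\M$ in the sense of Definition {\rm\ref{def:diff}}, and let $1<p<\infty$. Then $A_p$ is $R$-sectorial of angle at most $\omega_p$ and has a bounded $H_\infty$-calculus on $\Sigma_\sigma$ for every $\omega_p<\sigma<\pi$.
\end{theorem}

The number $\omega_p$ cannot be lowered, even for commutative $\M$, as the Ornstein--Uhlenbeck semigroup shows \cite{GMMST}.

To locate the numerical range we use the following commutative result; see \cite{Kri} and \cite{HKV}. Let $S$ be an operator on the complex functions over a finite set with a positive measure $\mu$. If $S$ is self-adjoint on $\ell_2(\mu)$ and contractive on $\ell_\infty$, then
\begin{equation}\label{eq:comm}
 \int(c-Sc)\,\overline c\,|c|^{p-2}\,d\mu\in\overline{\Sigma_{\omega_p}}\qquad\text{for every function }c,\quad p\ne2.
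\end{equation}

\begin{lemma}\label{lem:range}
Let $(T_t)$ be a diffusion semigroup, $p\ne2$, and $\vartheta=\pi/2-\omega_p$. Then $-e^{\pm i\vartheta}A_p$ generate contraction semigroups on $L_p$.
\end{lemma}
\begin{proof}
For $x\in L_p$ with polar decomposition $x=v|x|$, let $Jx=v|x|^{p-1}$. We first show that
\begin{equation}\label{eq:range}
 \tau\big((x-T_tx)(Jx)^*\big)\in\overline{\Sigma_{\omega_p}}.
\end{equation}
By continuity we may assume that $|x|=\sum_{j=1}^nc_je_j$, with $c_j>0$ and mutually orthogonal projections $e_j$ of trace $0<\mu_j<\infty$. The map $\iota(b)=\sum_jb_jve_j$ is an isometry from $\ell_q(\mu)$ into $L_q$ for all $1\le q\le\infty$. By duality, its Hilbert space adjoint $\iota^*$ is contractive for all these norms. Thus $S=\iota^*T_t\iota$ is self-adjoint on $\ell_2(\mu)$ and contractive on $\ell_\infty$. Since $x=\iota(c)$ and $Jx=\iota(c^{p-1})$, the expression in \eqref{eq:range} coincides with that in \eqref{eq:comm}.

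For $x\in\dom(A_p)$ we divide \eqref{eq:range} by $t$ and let $t\to0$. It follows that $e^{\pm i\vartheta}A_p$ are accretive. The operators $1+e^{\pm i\vartheta}A_p$ are surjective, because $\vartheta<\pi/2$ and $-A_p$ generates a contraction semigroup. The Lumer--Phillips theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p=2$ the spectral theorem applies. For $p\ne2$ we use Theorem \ref{thm:R} for the two operators from Lemma \ref{lem:range}. For every small $\delta>0$, it shows that $z(z-A_p)^{-1}$ is $R$-bounded on the sector
$$\{re^{i\gamma}:r>0,\ \omega_p+\delta\le\gamma\le\pi+\omega_p-\delta\}$$
and on its complex conjugate. Hence $A_p$ is $R$-sectorial of angle at most $\omega_p$. By Corollary \ref{cor:all} it has a bounded $H_\infty$-calculus on some sector, and Theorem \ref{thm:KW} yields the assertion.
\end{proof}

It is proved in \cite[Chapter 7]{JLX} that a bounded $H_\infty$-calculus on $L_p(\M)$ makes the norm on the closure of the range equivalent to the square function norm of any nonzero function of class $H_0$ on a larger sector. Taking the function $ze^{-z}$, we obtain the Littlewood--Paley--Stein inequalities, which we state for $p\ge2$.

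\begin{corollary}
Let $(T_t)$ be a diffusion semigroup and $2\le p<\infty$. On the closure of the range of $A_p$, the norm $\|x\|_p$ is equivalent to
$$\Big\|\Big(\int_0^\infty t\,|\partial_tT_tx|^2\,dt\Big)^{1/2}\Big\|_p+\Big\|\Big(\int_0^\infty t\,|(\partial_tT_tx)^*|^2\,dt\Big)^{1/2}\Big\|_p.$$
\end{corollary}

Maximal regularity requires contractivity for one exponent only.

\begin{corollary}
Let $1<p,q<\infty$, and let $-A$ generate an analytic semigroup on $L_p(\M)$ that is contractive on some sector around the positive half-axis. Then the mild solution of $u'+Au=f$, $u(0)=0$, satisfies
$$\|u'\|_{L_q(0,\infty;L_p)}+\|Au\|_{L_q(0,\infty;L_p)}\le C\|f\|_{L_q(0,\infty;L_p)}.$$
In particular, this holds for every diffusion semigroup.
\end{corollary}
\begin{proof}
Theorem \ref{thm:R}, applied to $e^{\pm i\vartheta}A$ with small $\vartheta>0$, shows that $A$ is $R$-sectorial of angle less than $\pi/2$. In a UMD space this implies the estimate, by the theorem of Weis \cite{Wei}.
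\end{proof}

\section{Further remarks}\label{sec:6}

For $p>2$, the proofs of Theorems \ref{thm:R} and \ref{thm:even} apply $A$ only to elements of the closed invariant subspace generated by the given data. Both theorems therefore hold, with the same proofs, for contraction semigroups on closed subspaces of $L_p(\M)$, provided $p>2$ and, in the second case, $p$ is even.

We do not know whether contractivity on a single space $L_p(\M)$ implies a bounded $H_\infty$-calculus for general $\M$ when neither $p$ nor $p'$ is an even integer. In that situation we have proved $R$-sectoriality only. The one step that uses the parity of $p$ is inequality \eqref{eq:pencil}.

\end{document}
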